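\documentclass[english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\hZ}{\widehat{Z}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ce}[1]{\lceil #1\rceil}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{The Saito module and the moduli of a normal surface singularity.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The topology of a normal surface singularity, possibly endowed with a germ of curve, is encoded by a weighted graph. We compute the dimension of the moduli space of all analytic structures with a given graph, with no assumption on the graph. Up to one explicit exception, it is the maximum of a quadratic function on the cycles with half-integral coefficients. We prove that no family of special singularities has more moduli than the generic one, and we determine the valuations of the logarithmic vector fields of a generic singularity.
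\end{abstract}

\maketitle

\section*{Introduction.}

Consider a germ of normal complex surface together with a germ of reduced curve on it, possibly empty. Its topology is described by the weighted dual graph $\Gamma$ of a good resolution. Once $\Gamma$ is fixed, the analytic type usually still depends on continuous parameters. The \emph{number of moduli} of $\Gamma$ is the largest dimension of a family with graph $\Gamma$ in which each analytic type occurs at most countably many times. We denote it by $\dim\MM(\Gamma)$. The problem is to read it from $\Gamma$.

When the surface is smooth, this is the moduli problem for plane curves, initiated by Ebey in 1965 \cite{Ebey} and by Zariski in 1973 \cite{Zariski}. Between 1978 and 1988, Delorme \cite{Delorme}, Granger \cite{Granger}, and Brian\c{c}on, Granger and Maisonobe \cite{BGM} treated the quasi-homogeneous topological types. In 2011, Hefez and Hernandes classified the plane branches \cite{HH}. Genzmer obtained the generic dimension of the moduli space of a branch \cite{G1}; see also \cite{FR}. In 2020 \cite{G2}, he related the reducible case to the \emph{Saito module} of vector fields tangent to the curve \cite{Saito}, and proved a lower bound for their multiplicities when the curve is generic. This led to an algorithm for the generic dimension, first for unions of smooth curves \cite{G3} and, in 2024, for all plane curves \cite{G4}. The algorithm proceeds by induction on the blowing-ups that produce the resolution from $(\CC^2,0)$.

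For a singular surface there is no such induction, and much less is known. In 1973, Laufer constructed complete deformations with constant graph \cite{LauferDef} and listed the graphs without moduli \cite{LauferTaut}. Park and Shin recently gave a new proof of his list of taut graphs \cite{PS}. The tangent space of the problem is the first cohomology group of the sheaf of logarithmic vector fields on the resolution \cite{Wahl76}. In 2016, Wahl computed it for some classes of rational graphs, in support of a conjectural upper bound \cite{Wahl}. In 2018, Nagy and N\'emethi found the geometric genus and the cohomology of natural line bundles of a generic singularity whose graph is a tree of rational curves \cite{NN}. They point out that very little is known about the moduli space itself.

In this article we compute $\dim\MM(\Gamma)$ for every graph. Let $E=\sum E_i$ be the exceptional divisor, $C$ the strict transform of the curve, $D=E+C$, and $K$ the canonical class. Let $g_i$ be the genus of $E_i$ and $\delta_i=(D-E_i)\cdot E_i$ its valency. A \emph{cycle} will be a sum $Z=\sum Z_iE_i$ with $Z_i\in\{0,\frac12,1,\frac32,\dots\}$. Let $n(Z)$ be the number of double points of $E$ at which both coefficients of $Z$ are non-integral. With $\chi(A)=-\frac12A\cdot(A+K)$, we set
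\[
q(Z)=(K+D)\cdot\ce{Z}-\chi(\fl{Z})-\chi(\ce{Z})-n(Z)
\]
and
\[
m(\Gamma)=\max\Big\{\max_Z q(Z),\ \max_i\,(4g_i-3+\delta_i)\Big\}.
\]
These integers depend only on $\Gamma$. The function $q$ is $Z^2$ up to terms of at most linear growth, so it has a maximum.

\begin{thm*}
For every graph $\Gamma$, one has
\[
\dim\MM(\Gamma)=m(\Gamma).
\]
Moreover, if $\Theta$ is the sheaf of vector fields tangent to $D$, then $h^1(\Theta)\geq m(\Gamma)$ for every analytic structure, with equality for the generic one.
\end{thm*}

Thus a locus of special singularities, for instance of Gorenstein or hypersurface ones, never carries more moduli than the generic locus. The terms $4g_i-3+\delta_i$ matter only if $\Gamma$ is an \emph{irrational star}. By this we mean a tree with a vertex $c$, the centre, such that $g_c\geq1$, while $g_j=0$ and $\delta_j\leq2$ for all $j\neq c$.

Section 1 sets up the moduli problem. It also introduces a half-integral order for vector fields along each $E_i$, in which being dicritical counts for one half.

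Sections 2 and 3 contain the proof. A linear form on $H^1(\Theta)$ is the polar part $\alpha$ of a meromorphic tensor. If $X$ is a truncated logarithmic vector field, then the Lie derivative $\Lie_X\alpha$ is conormal to any family at its general point. The number of moduli is therefore controlled by the kernel of $X\mapsto\Lie_X\alpha$. In Section 2, we show that this kernel comes only from a resonance on components of positive genus. In Section 3, each resonance is compensated by a period which has to be constant along the family. The same argument gives the valuations of the Saito module.

\begin{thm*}
Suppose that $\Gamma$ is not an irrational star and that the analytic structure is very general. A cycle $L$ is the cycle of orders of a vector field tangent to $D$ if and only if $q(Z)<q(L)$ for every cycle $Z>L$.
\end{thm*}

The idea of differentiating a tensor along a deformation that it is known to follow comes from \cite{G1,G2}. The shape of the formulas, and the use of Laufer's duality on the cohomological cycle, have their model in the results of \cite{NN} on line bundles.

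Finally, Section 4 contains examples. As a check, we recover Granger's formula and the lower bound of \cite{G2}.

\section{Moduli space of a weighted graph.}

\subsection{Pairs and families.}

A \emph{pair} is a germ along $E$ of a smooth complex surface $M$ with a reduced simple normal crossing divisor $D=E+C$. Here $E=\sum E_i$ is compact, connected and negative definite, and $C$ is a finite, possibly empty, union of germs of smooth curves. The graph $\Gamma$ records the genera and the intersection numbers. By \cite{Grauert}, pairs are exactly the good resolutions of normal surface germs endowed with a curve.

We denote by $\MM(\Gamma)$ the set of pairs with graph $\Gamma$, up to isomorphisms respecting the labels of the components. If $\Gamma$ comes from a minimal good resolution, this is the set of analytic types of singularities with graph $\Gamma$, up to the action of a finite group.

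A \emph{family} is a submersion $\pi:\mathcal M\to T$ onto a connected complex manifold, with a divisor $\mathcal D=\mathcal E+\mathcal C$. We require that $\mathcal E$ be proper over $T$, that $(\mathcal M,\mathcal D)$ be locally on $\mathcal M$ a product over $T$, and that the fibres be pairs with graph $\Gamma$.

\begin{defn}
The number $\dim\MM(\Gamma)$ is the supremum of $\dim T$ over the families for which the map $T\to\MM(\Gamma)$ has at most countable fibres.
\end{defn}

All sheaves are restricted to $E$, and cohomology is taken on $E$. The letter $K$ also denotes the sheaf $\Omega^2_M$. The $\delta_i$ points where $E_i$ meets the rest of $D$ are called \emph{marked}. Near an unmarked point we use coordinates $(x,y)$ with $E_i=\{x=0\}$, and we put $\theta=\dd x/x$. Near a marked point we use coordinates $(x,z)$ with $E_i=\{x=0\}$ and $D=\{xz=0\}$.

The sheaf $\Theta$ of vector fields tangent to $D$ fits into the exact sequence
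\begin{equation}\label{eq:atiyah}
0\to\OO_{E_i}\to\Theta|_{E_i}\to\OO(-K-D)|_{E_i}\to0 .
\end{equation}
The first map sends $1$ to $x\partial_x$. The quotient is the sheaf of vector fields on $E_i$ vanishing at the marked points, and its degree is $2-2g_i-\delta_i$.

We will use two elementary facts repeatedly. The second is the linear case of the index formula of Camacho and Sad \cite{CS}.

\begin{lem}\label{lem:max}
Let $A=\sum A_iE_i$ have real coefficients. If $A\cdot E_i\geq0$ whenever $A_i>0$, then $A\leq0$.
\end{lem}

\begin{proof}
The positive part $A_+$ satisfies $A_+\cdot E_i\geq A\cdot E_i\geq0$ on its support. Hence $A_+^2\geq0$, and $A_+=0$.
\end{proof}

\begin{lem}\label{lem:res}
Let $\omega$ be a global section of $\Omega^1(\log D)|_{E_i}$ and $r\in\CC$ its residue along $E_i$. At a marked point $p$, write $\omega(p)=r\frac{\dd x}{x}+r_p\frac{\dd z}{z}$. Then
\[
rE_i^2+\sum_p r_p=0.
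\]
\end{lem}

\begin{proof}
Let $s$ be a non-zero meromorphic section of the conormal bundle, seen as a function on the normal bundle. Then $\omega-r\,\dd s/s$ is a meromorphic $1$-form on $E_i$, and the sum of its residues is $\sum r_p+rE_i^2$.
\end{proof}

In particular,
\begin{equation}\label{eq:h0}
g_i\geq1\ \Longrightarrow\ h^0(\Theta|_{E_i})=1 .
\end{equation}
Indeed, the quotient in (\ref{eq:atiyah}) then has a non-zero section only if it is trivial and $\delta_i=0$. A lift of this section would be annihilated by a form $\omega$ with $r=1$, which would give $E_i^2=0$.

\subsection{The half-integral filtration.}

For a cycle $Z$, let $\Theta_Z\subset\Theta$ be the locally free subsheaf generated at an unmarked point of $E_i$ by
\[
x^{\fl{Z_i}}\,x\partial_x\quad\text{and}\quad x^{\ce{Z_i}}\,\partial_y ,
\]
and at a point of $E_i\cap E_j$ by
\[
x^{\fl{Z_i}}z^{\ce{Z_j}}\,x\partial_x\quad\text{and}\quad x^{\ce{Z_i}}z^{\fl{Z_j}}\,z\partial_z .
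\]
At a point of $C$ we use the same formula with $Z_j=0$. This does not depend on the coordinates: $\Theta_{E_i/2}$ consists of the sections of $\Theta$ inducing the zero vector field on $E_i$, and $\Theta_{Z+E_i}=\Theta_Z(-E_i)$. The \emph{cycle of orders} of a non-zero $X\in H^0(\Theta)$ is the largest $Z$ such that $X\in H^0(\Theta_Z)$.

Comparing generators gives
\begin{equation}\label{eq:graded}
\Theta_Z/\Theta_{Z+E_i/2}\simeq
\begin{cases}
\OO(-K-D-\fl{Z})|_{E_i}&\text{if }Z_i\text{ is an integer},\\
\OO(E_i-\ce{Z})|_{E_i}&\text{otherwise.}
\end{cases}
\end{equation}

\begin{lem}\label{lem:chi}
For cycles $L\leq Z$, one has $\chi(\Theta_L/\Theta_Z)=q(L)-q(Z)$.
\end{lem}

\begin{proof}
We use $\chi(A+E_i)-\chi(A)=1-g_i-A\cdot E_i$. If $Z_i$ is an integer, adding $E_i/2$ to $Z$ adds $E_i$ to $\ce Z$ and adds $(\ce Z-\fl Z)\cdot E_i$ to $n(Z)$. So $q$ increases by $(K+D+\fl Z)\cdot E_i+g_i-1$. Otherwise, it adds $E_i$ to $\fl Z$ and subtracts $(\ce Z-\fl Z-E_i)\cdot E_i$ from $n(Z)$. So $q$ increases by $(\ce Z-E_i)\cdot E_i+g_i-1$. In both cases the increase is minus the Euler characteristic of (\ref{eq:graded}).
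\end{proof}

Fix an integral cycle $F$ with $F\cdot E_i<0$ for all $i$. If $k$ exceeds a bound depending only on $\Gamma$ and $L$, then (\ref{eq:graded}) shows that $\Theta_{L+kF}/\Theta_{L+(k+1)F}$ has no $H^1$. By the theorem on formal functions,
\begin{equation}\label{eq:vanish}
H^1(\Theta_{L+kF})=0\qquad\text{and}\qquad H^1(\Theta_L)=H^1(\Theta_L/\Theta_{L+kF}).
\end{equation}
Coherent sheaves have no $H^2$ on $E$, so Lemma \ref{lem:chi} gives
\begin{equation}\label{eq:lower}
h^1(\Theta_L)\geq h^1(\Theta_L/\Theta_Z)=q(Z)-q(L)+h^0(\Theta_L/\Theta_Z)\qquad(L\leq Z).
\end{equation}
Since $q(E_i)=4g_i-4+\delta_i$ and $h^0(\Theta|_{E_i})\geq1$, every pair satisfies
\begin{equation}\label{eq:lowerm}
h^1(\Theta)\geq m(\Gamma).
\end{equation}

\subsection{Jumps and duality.}

Let $\sigma$ be a finite union of disjoint smooth oriented circles in $E$ avoiding the marked points. A section of a sheaf $\mathcal F$ \emph{with jumps along} $\sigma$ is a section on $E\setminus\sigma$ that extends across $\sigma$ from each side. Its \emph{jump} is the left extension minus the right one.

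A section $s$ of $\mathcal F$ along $\sigma$ defines a class $[\sigma,s]\in H^1(\mathcal F)$, which vanishes exactly when $s$ is such a jump. Let $\Delta$ be a union of small closed unmarked discs, one in each $E_i$. Both $\Delta$ and the closure of its complement have fundamental systems of Stein neighborhoods \cite{Siu}. So, if $\mathcal F$ is coherent, every class is of the form $[\partial\Delta,s]$.

For a $2$-form $\varphi$ defined near $\sigma$ with poles along $E$, we write $\oint_\sigma\varphi$ for its integral over the boundary of a thin tube around $E$ above $\sigma$, divided by $2\pi\sqrt{-1}$. This integral vanishes on holomorphic forms and on exact forms. Up to a universal constant, it is the trace of the class $[\sigma,\varphi]\in H^1(K(*E)/K)$. In particular,
\begin{equation}\label{eq:stokes}
\oint_\sigma\varphi=0\quad\text{if $\varphi$ is the jump of a section of }K(*E)/K .
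\end{equation}

Put $Q_Z=\mathcal Hom(\Theta_Z,K)$ and $Q=Q_0=\Omega^1(\log D)\otimes K$. These are subsheaves of $Q(*E)$, increasing with $Z$. Serre duality, in the form given by Laufer \cite{LauferRat}, states that for $L\leq Z$ the pairing
\begin{equation}\label{eq:duality}
H^0(Q_Z/Q_L)\times H^1(\Theta_L/\Theta_Z)\to\CC,\qquad(\alpha,[\sigma,\zeta])\mapsto\oint_\sigma\alpha(\zeta)
\end{equation}
is perfect. By (\ref{eq:vanish}), the space
\[
W_L=H^0(Q(*E)/Q_L)
\]
is dual to $H^1(\Theta_L)$. The \emph{polar cycle} of $\alpha\in W_L$ is the smallest $Z\geq L$ such that $\alpha\in H^0(Q_Z/Q_L)$.

\subsection{The Kodaira--Spencer map.}

Consider a family and a vector $v$ tangent to $T$ at $t$. Extend $v$ to a vector field on $T$, and lift it to a vector field $\xi$ tangent to $\mathcal D$, with a jump $\zeta$ along $\partial\Delta$. The Kodaira--Spencer map is
\[
\rho_t(v)=[\partial\Delta,\zeta]\in H^1(\Theta_t).
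\]
By (\ref{eq:vanish}), it is induced by a morphism of coherent sheaves on $T$ with target $R^1\pi_*(\Theta/\Theta_{kF})$, where $\Theta$ now stands for the sheaf of vertical logarithmic vector fields. The target commutes with base change. Hence $h^1(\Theta_t)$ and $\rank\rho_t$ are constant outside a proper analytic subset of $T$, and the surjectivity of $\rho_t$ is an open condition.

A family is \emph{complete} if $\rho_t$ is onto for every $t$. Every pair belongs to a complete family, as in \cite{LauferDef}. Indeed, take a basis $[\partial\Delta,\zeta_k]$ of $H^1(\Theta)$, and reglue a neighborhood of $\Delta$ to a neighborhood of its complement by $\exp(\sum t_k\zeta_k)$.

\begin{prop}\label{prop:dim}
The number $\dim\MM(\Gamma)$ is the supremum, over all families with graph $\Gamma$, of the generic rank of the Kodaira--Spencer map.
\end{prop}

\begin{proof}
Suppose that $\rho$ is not generically injective. Integrating a local section of its kernel, we get a disc in $T$, with coordinate $s$, along which $h^1(\Theta_s)$ is constant and $\rho_s(\partial_s)=0$. Restrict the family to this disc. After shrinking, $\pi$ is $1$-convex \cite{Riem}, so $R^1\pi_*$ preserves coherence \cite{KS}. By (\ref{eq:vanish}) and Nakayama's lemma, $R^1\pi_*\Theta_{kF}$ vanishes near $0$. Thus $R^1\pi_*\Theta$ embeds into the locally free sheaf $R^1\pi_*(\Theta/\Theta_{kF})$, in which the obstruction to lifting $\partial_s$ is zero. So $\partial_s$ lifts to a vector field tangent to $\mathcal D$ near the central exceptional divisor. Its flow identifies the nearby fibres, and $T\to\MM(\Gamma)$ has an uncountable fibre.

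Conversely, a family of generic rank $r$ has an $r$-dimensional subfamily on which $\rho$ is everywhere injective. We show that, for such a family, $T\to\MM(\Gamma)$ has at most countable fibres. Let $\Sigma_t\subset M_t$ be the compact space defined by $\OO(-kF-E)$, endowed with its subspace $C_t\cap\Sigma_t$. The labelled isomorphisms from a fixed $\Sigma_{t_0}$ to the $\Sigma_t$ form a complex space over $T$ \cite{Pourcin}, which has countably many irreducible components \cite{Fujiki}. If its image is uncountable, the family of the $\Sigma_t$ is trivial along some embedded disc of $T$. The trivialization is locally induced by lifts of $\partial_s$ tangent to $\mathcal D$. Two such lifts differ by a vector field with coefficients in $\OO(-kF-E)$, hence by a section of $\Theta_{kF}$. By (\ref{eq:vanish}), $\rho(\partial_s)=0$, a contradiction.
\end{proof}

\section{Vector fields preserving a polar part.}\label{sec:kernel}

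Throughout this section the pair is fixed, and no genericity is assumed.

\subsection{The Lie derivative.}

For a vector field $X$ and a meromorphic section $\alpha$ of $\Omega^1\otimes K$, the Lie derivative is given by
\[
(\Lie_X\alpha)(\zeta)=\dd\,\iota_X\big(\alpha(\zeta)\big)-\alpha([X,\zeta]).
\]
It follows that
\begin{equation}\label{eq:skew}
(\Lie_X\alpha)(X)=\dd\,\iota_X\big(\alpha(X)\big)
\qquad\text{and}\qquad
\oint_\sigma(\Lie_X\alpha)(\zeta)=-\oint_\sigma(\Lie_\zeta\alpha)(X).
\end{equation}

\begin{lem}\label{lem:lie}
The sheaves $\Theta_Z$ and $Q_Z$ are stable under Lie derivatives along sections of $\Theta$. If $X\in\Theta_Z$ and $\alpha\in Q_Z$, then $\Lie_X\alpha\in Q$.
\end{lem}

\begin{proof}
The first claim holds because these sheaves are preserved by the local flows tangent to $D$. For the second, let $\zeta\in\Theta$. Then $[X,\zeta]\in\Theta_Z$, so $\alpha([X,\zeta])$ is holomorphic. The form $\alpha(\zeta)$ is a section of $K(\ce Z)$, and the coefficients of $X$ in the basis $\partial_x,\partial_y$ are divisible by $x^{\ce{Z_i}}$. So $\iota_X(\alpha(\zeta))$ is holomorphic too.
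\end{proof}

Hence, for $L\leq Z$, the Lie derivative induces a bilinear map
\[
\Theta_L/\Theta_Z\times Q_Z/Q_L\to Q_Z/Q .
\]
At an unmarked point of $E_i$, write
\begin{equation}\label{eq:initial}
X=x^a(h\,x\partial_x+f\partial_y)+\cdots,\qquad
\alpha=x^{-b}(u\,\theta+w\,\dd y)\otimes\theta\wedge\dd y+\cdots,
\end{equation}
where $h,f,u,w$ are functions of $y$ and the dots stand for higher powers of $x$. The order of $X$ is $a$ if $f\neq0$, and $a+\frac12$ if $f=0\neq h$. The polar order of $\alpha$ is $b+1$ if $u\neq0$, and $b+\frac12$ if $u=0\neq w$.

For the initial part $X_0$ of $X$, one has
\[
\Lie_{X_0}\theta=\dd(x^ah),\qquad\Lie_{X_0}\dd y=\dd(x^af),\qquad\Lie_{X_0}(\theta\wedge\dd y)=x^a(f'+ah)\,\theta\wedge\dd y .
\]
This gives $\Lie_X\alpha=x^{a-b}(R_1\theta+R_2\,\dd y)\otimes\theta\wedge\dd y+\cdots$, with
\begin{equation}\label{eq:R}
\begin{aligned}
R_1&=(fu)'+(2a-b)hu+afw,\\
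R_2&=fw'+2f'w+(a-b)hw+h'u .
\end{aligned}
\end{equation}
If $a\leq b$ and $\Lie_X\alpha\in Q$, then $R_1=R_2=0$. The converse holds when $a=b$.

\subsection{Truncated vector fields with jumps.}\label{sub:setting}

Fix a cycle $L$ and an element $\alpha\in W_L$ with polar cycle $Z$. Put $b_i=\ce{Z_i}-1$ and $B=\sum b_iE_i$. Along $E_i$, we always write $\alpha$ as in (\ref{eq:initial}) with $b=b_i$.

The cycles $\hZ\geq Z$ such that $H^0(\Theta_Z/\Theta_{\hZ})=0$ satisfy $q(\hZ)\geq q(Z)$, so there are finitely many of them. We fix a maximal one. Then every line bundle $\Theta_{\hZ}/\Theta_{\hZ+E_j/2}$ has a non-zero section, and (\ref{eq:graded}) yields the following properties.
\begin{enumerate}
\item[$(P_1)$] If $\hZ_j=\frac12$, then $\hZ_k=0$ for every neighbor $k$ of $j$.
\item[$(P_2)$] If $\hZ_j=0$ and $\hZ_k\geq1$ for some neighbor $k$ of $j$, then $g_j=0$ and $\delta_j=1$.
\end{enumerate}

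Let $I$ be the set of vertices $i$ such that $g_i\geq1$ and $Z_i$ is an integer at least equal to $\max(2,L_i+1)$. For $i\in I$, the coefficients $u$ and $w$ do not depend on the local representative of $\alpha$, and $u\neq0$. Choose a non-separating circle $\gamma_i\subset E_i$ avoiding the marked points and the zeros of $u$. Choose coordinates $(x,y)$ on a neighborhood of $\gamma_i$, with $y$ ranging in an annulus. They exist because an annulus has Stein neighborhoods, and the line bundle $\OO(E_i)$ is trivial near it. Set
\begin{equation}\label{eq:Y}
Y_i=x^{b_i}\Big(\frac1u\,\partial_y-\frac{w}{u^2}\,x\partial_x\Big).
\end{equation}
This is a section of $\Theta_L$ along $\gamma_i$, and not a section of $\Theta_Z$. The form $\alpha(Y_i)$ is holomorphic, and substitution in (\ref{eq:R}) shows that $\Lie_{Y_i}\alpha\in Q$.

Fix a subset $J\subset I$. Let $\mathfrak g$ be the space of sections of $\Theta_L/\Theta_{\hZ}$ with jumps along the $\gamma_i$, $i\in J$, whose jump along $\gamma_i$ is a constant multiple $c_iY_i$ of $Y_i$. Since $\Lie_{Y_i}\alpha\in Q$, we get a linear map
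\[
\mathfrak L:\mathfrak g\to W_0,\qquad X\mapsto\Lie_X\alpha .
\]
The goal of this section is the following description of its kernel.

\begin{prop}\label{prop:kernel}
Let $X\in\ker\mathfrak L$ be non-zero. Then one of the following holds.
\begin{enumerate}
\item[(a)] There is a vertex $i\in I$ with $Z_i=2a+1$, $a\geq1$ an integer, along which
\[
X=x^ah\,x\partial_x+\cdots,\qquad h\neq0,\qquad uh'=awh .
\]
\item[(b)] The graph $\Gamma$ is an irrational star with centre $c$, and $L<Z\leq E_c$.
\end{enumerate}
\end{prop}

We fix such an $X$ until the end of the section.

\subsection{Active vertices.}

The image of $X$ in $\Theta_L/\Theta_Z$ is non-zero. Otherwise all the $c_i$ would vanish, and $X$ would belong to $H^0(\Theta_Z/\Theta_{\hZ})=0$.

Let $V$ be the largest cycle with $L\leq V\leq Z$ such that $X$ takes its values in $\Theta_V/\Theta_{\hZ}$. Each coefficient $V_i$ can be read at any unmarked point of $E_i$, because $\gamma_i$ does not separate. A vertex is \emph{active} if $V_i<Z_i$. There is at least one active vertex. Put
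\[
a_i=\fl{V_i},\qquad p_i=b_i-a_i,\qquad P=\sum p_iE_i .
\]
Along $E_i$, we write $X$ as in (\ref{eq:initial}) with $a=a_i$. If $i$ is active, then $p_i\geq0$. If not, then $p_i=-1$ when $Z_i$ is an integer, and $p_i=0$ otherwise.

At a point of $E_i\cap E_j$, local representatives of $X$ and $\alpha$ are written
\begin{equation}\label{eq:corner}
\begin{aligned}
X&=x^{a_i}z^{a_j}\big(\tilde h\,x\partial_x+\tilde f\,z\partial_z\big),\\
\alpha&=x^{-b_i}z^{-b_j}\Big(\tilde u\frac{\dd x}{x}+\tilde w\frac{\dd z}{z}\Big)\otimes\frac{\dd x}{x}\wedge\frac{\dd z}{z},
\end{aligned}
\end{equation}
with holomorphic coefficients. The same holds at a point of $C$, with $a_j=0$ and $b_j=-1$.

\begin{lem}\label{lem:types}
At an active vertex $i$, one has $R_1=R_2=0$, and $i$ is of one of the following types:
\begin{enumerate}
\item[(I)] $f=0$, $hu\neq0$, $b_i=2a_i$ and $uh'=a_iwh$;
\item[(II)] $fu\neq0$;
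\item[(III)] $u=0$, $fw\neq0$ and $a_i=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $L_i\leq V_i<Z_i$, local representatives of $X$ and $\alpha$ have order $V_i$ and polar order $Z_i$. The equations hold because $a_i\leq b_i$.

Suppose that $f=0$. If $u=0$, then $R_2=0$ gives $a_i=b_i$, that is $V_i=Z_i$, which is excluded. So $u\neq0$, and the equations give (I). If $f\neq0$ and $u=0$, then $R_1=a_ifw$, which gives (III).
\end{proof}

\begin{lem}\label{lem:J}
If $i\in J$, then $a_i\geq1$.
\end{lem}

\begin{proof}
Suppose that $a_i=0$. As $b_i\geq1$, the vertex $i$ is active and not of type (I), and $f$ has no jump. So $f\partial_y$ is a non-zero vector field on $E_i$ vanishing at the marked points. This forces $g_i=1$ and $D=E_i$. But then $u$ defines a non-zero section of $K(Z)|_{E_i}$, whose degree is $b_iE_i^2<0$.
\end{proof}

\subsection{A holomorphic $1$-form.}

To local representatives of $X$ and $\alpha$, we associate the forms
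\[
\tau=\alpha(X),\qquad\eta=\iota_X\tau .
\]
They have poles only along $E$, and $\dd\eta$ is holomorphic by (\ref{eq:skew}). Along $E_i$,
\begin{equation}\label{eq:eta}
\begin{aligned}
\tau&=x^{a_i-b_i}(hu+fw)\,\theta\wedge\dd y+\cdots,\\
\eta&=x^{2a_i-b_i}(hu+fw)(h\,\dd y-f\theta)+\cdots.
\end{aligned}
\end{equation}

\begin{lem}\label{lem:eta}
Suppose that case (b) of Proposition \ref{prop:kernel} does not hold. Then $\eta$ is holomorphic, and its pull-back to each $E_i$ is a well defined global $1$-form. In particular, there is no vertex of type (III), and the vertices of type (I) have positive genus.
\end{lem}

\begin{proof}
\emph{Step 1: the ambiguity of $\eta$.} Two local representatives of $\alpha$ differ by a section of $Q_L$. Two local representatives of $X$ differ by a section $\zeta$ of $\Theta_{\hZ}$, to which one has to add $\zeta=c_iY_i$ when crossing $\gamma_i$. All these changes modify $\tau$ by a holomorphic form. The contraction of a holomorphic $2$-form with a section of $\Theta$ belongs to
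\[
\Omega^1(\log E)(-E),
\]
the sheaf of holomorphic $1$-forms with zero pull-back to every $E_i$. It remains to examine $\iota_\zeta\tau$, and it is enough to do so at unmarked points.

If $\zeta=Y_i$, then $\iota_\zeta\tau\in x^{a_i}\Omega^1(\log E)$, and $a_i\geq1$ by Lemma \ref{lem:J}. If $\zeta\in\Theta_{\hZ}$, then the coefficient of $\theta$ in $\iota_\zeta\tau$ is divisible by $x$. The coefficient of $\dd y$ is holomorphic. It is divisible by $x$ unless $\fl{\hZ_i}=b_i$, $a_i=0$ and $hu+fw\neq0$. In that case $\hZ_i=Z_i=b_i+\frac12$, so $u=0$ and $i$ is of type (III).

Thus two determinations of $\eta$ always differ by a holomorphic form. They differ by a section of $\Omega^1(\log E)(-E)$, unless some vertex of type (III) has $\hZ_i=Z_i$.

\emph{Step 2: the poles of $\eta$ are logarithmic.} Let $N=\sum N_iE_i$ be the smallest integral cycle such that $\eta\in\Omega^1(\log E)(N)$. Suppose that $N_i>0$, and write
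\[
\eta=x^{-N_i}(\phi\,\theta+\psi\,\dd y)+\cdots .
\]
Since $\dd\eta$ is holomorphic, $\phi'+N_i\psi=0$, and so $\phi\neq0$. By Step 1, the residue $x^{-N_i}\phi$ is a global holomorphic section of $\OO(N)|_{E_i}$. Hence $N\cdot E_i\geq0$, and Lemma \ref{lem:max} gives $N=0$.

\emph{Step 3: the exception in Step 1 does not occur.} Let $i$ be of type (III) with $\hZ_i=Z_i$. By Step 2 and (\ref{eq:eta}), $b_i=0$, so $\hZ_i=\frac12$. The residue $-f^2w$ of $\eta$ along $E_i$ is a non-zero global holomorphic function, hence a non-zero constant. By $(P_1)$, all neighbors $j$ of $i$ have $b_j=-1$. So (\ref{eq:corner}) shows that this residue vanishes at every marked point. Therefore $D=E_i$, and $f\partial_y$ vanishes nowhere, so $g_i=1$. As $L<Z=E_i/2$, we are in case (b), which was excluded.

\emph{Step 4: the residues vanish.} By the previous steps, $\eta$ defines a global section of $\Omega^1(\log E)|_E$. Let $r_i$ be its residue along $E_i$. Lemma \ref{lem:res} gives $(\sum_jr_jE_j)\cdot E_i=0$ for every $i$. So all the $r_i$ vanish, $\eta$ is holomorphic, and its pull-backs are well defined.

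Finally, by (\ref{eq:eta}), $\eta$ has a pole at a vertex of type (III). At a vertex of type (I), its pull-back is $h^2u\,\dd y\neq0$.
\end{proof}

\subsection{Existence of a dicritical component.}

\begin{lem}\label{lem:typeI}
Suppose that case (b) does not hold. Then there is a vertex of type (I).
\end{lem}

\begin{proof}
Otherwise, by Lemma \ref{lem:eta}, all the active vertices are of type (II). At such a vertex, $V_i=a_i$ and $Z_i=b_i+1$. So the coefficients $h,f,u,w$ do not depend on the local representatives.

Evaluate the $2$-form $\alpha(x\partial_x)$ on $(x\partial_x,X)$. The initial part $x^{-p_i}fu$ of the result does not depend on the coordinates. At a marked point, it equals $x^{-p_i}z^{-p_j}\tilde f\tilde u$. It is therefore a non-zero holomorphic section of $\OO(P-C)|_{E_i}$. It has no jump, except when $i\in J$ and $p_i=0$, where the jump is the constant $c_i$.

In particular $P\cdot E_i\geq0$ whenever $p_i>0$, and Lemma \ref{lem:max} gives $P\leq0$. So at every active vertex $p_i=0$, and $fu$ is a holomorphic function with a constant jump. If this jump $c_i$ were not zero, the imaginary part of $fu/c_i$ would be a non-constant harmonic function on $E_i$. Hence $fu$ is a constant $\kappa_i\neq0$. It follows that $E_i$ does not meet $C$, that $p_j=0$ for every neighbor $j$, and that $\tilde f\tilde u=\kappa_i$ at each marked point. Thus
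\[
\omega_i=\theta+\frac wu\,\dd y
\]
is a global section of $\Omega^1(\log D)|_{E_i}$. In the notation of Lemma \ref{lem:res}, it has $r=1$ and $r_p=(\tilde w/\tilde u)(p)$.

We claim that $hu+fw=0$. If $a_i\neq0$, this follows from
\[
0=R_1=(fu)'+a_i(hu+fw).
\]
If $a_i=0$, it follows from (\ref{eq:eta}), since $\eta$ is holomorphic.

Let $p\in E_i\cap E_j$. If $j$ is not active, then $p_j=0$ means that $Z_j$ is not an integer. So $\tilde w$ is divisible by $z$, and $r_p=0$. If $j$ is active, exchanging $x$ and $z$ in (\ref{eq:corner}) gives $\kappa_j=-\tilde h\tilde w$ at $p$. Since $\tilde h\tilde u+\tilde f\tilde w=0$ at $p$, we get $\kappa_j=\kappa_ir_p^2$. Lemma \ref{lem:res} now yields
\[
-E_i^2\,|\kappa_i|^{1/2}\leq\sum_{j\neq i,\ j\text{ active}}(E_i\cdot E_j)\,|\kappa_j|^{1/2}
\]
for every active $i$. This contradicts Lemma \ref{lem:max}, applied to the sum of the $|\kappa_i|^{1/2}E_i$ over the active vertices.
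\end{proof}

\subsection{The radial case.}

\begin{lem}\label{lem:star}
Let $c$ be a vertex of type (I) with $a_c=0$ and $g_c\geq1$. Then $\Gamma$ is an irrational star with centre $c$, and $Z=E_c$.
\end{lem}

\begin{proof}
Here $b_c=0$ and $Z_c=1$. The jumps of $X$ lie in $\Theta(-E)$, so $X$ induces a global section of $\Theta|_{E_j}$ whenever $\hZ_j\geq1$. On $E_c$, this section is a non-zero constant multiple of $x\partial_x$, and we normalize the constant to be $1$.

Start from a double point of $E$ lying on $E_c$. We construct a chain $c=j_0,j_1,j_2,\dots$ such that, at the $k$-th double point, the value of $X$ is
\[
\lambda_k\,z\partial_z-\lambda_{k-1}\,x\partial_x,\qquad E_{j_{k-1}}=\{z=0\},\quad E_{j_k}=\{x=0\}.
\]
Here $\lambda_0=0$, $\lambda_1=1$ and $\lambda_{k+1}=-E_{j_k}^2\lambda_k-\lambda_{k-1}$. Thus $\lambda_{k+1}$ is the determinant of the opposite of the intersection matrix of $E_{j_1},\dots,E_{j_k}$, and it is positive.

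Suppose the chain is constructed up to $j=j_k$, with $\hZ_{j_{k-1}}\geq1$. By $(P_1)$ and $(P_2)$, there are two cases. In the first, $\hZ_j=0$, $g_j=0$ and $\delta_j=1$, and the chain stops. In the second, $\hZ_j\geq1$. As $\lambda_k\neq0$, $X$ then induces a non-zero vector field on $E_j$ vanishing at the marked points. So $g_j=0$ and $\delta_j\leq2$.

If $E_j$ carries a second double point of $E$, the eigenvalue of this vector field there is $-\lambda_k$. Apply Lemma \ref{lem:res} to the form of residue $1$ that annihilates $X$ along $E_j$. It shows that the coefficient of $x\partial_x$ at that point is $\lambda_{k+1}$, and the construction goes on. Otherwise the chain stops.

This proves that $\Gamma$ is an irrational star with centre $c$. In both cases above, we also have $L_j=0$.

Now let $j\neq c$ satisfy $b_j\geq0$. The initial part of $\alpha$ is a non-zero section of $\Omega^1(\log D)\otimes K(E+B)|_{E_j}$. The bundle $\Omega^1(\log D)|_{E_j}$ is an extension of line bundles of degrees $0$ and $\delta_j-2\leq0$. Hence $(K+E+B)\cdot E_j\geq0$. In other words, $B\cdot E_j\geq0$, and $B\cdot E_j\geq1$ if $j$ is the last vertex of its chain.

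As $b_c=0$, Lemma \ref{lem:max} gives $B\leq0$. If a chain contained a vertex $j\neq c$ with $b_j=0$, the farthest one from $c$ would violate these inequalities. So $Z_j=0$ for all $j\neq c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kernel}]
Suppose that (b) does not hold. By Lemmas \ref{lem:eta} and \ref{lem:typeI}, there is a vertex $i$ of type (I), and $g_i\geq1$. We have $L<Z$ because $i$ is active, so Lemma \ref{lem:star} shows that $a_i\geq1$. Then $Z_i=2a_i+1$ and $L_i\leq a_i+\frac12\leq Z_i-1$. Hence $i\in I$, and (a) holds.
\end{proof}

\section{Dimension of the moduli space and generic Saito module.}

\subsection{The corank of the Kodaira--Spencer map.}

Both theorems of the introduction follow from the next inequality, which holds for an arbitrary family.

\begin{prop}\label{prop:main}
Consider a family with graph $\Gamma$ and a cycle $L$. For $t$ outside a proper analytic subset of $T$, one of the following holds on the fibre $M_t$.
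\begin{enumerate}
\item There is a cycle $\hZ\geq L$ such that
\[
h^1(\Theta)-\rank\rho_t\ \geq\ h^1(\Theta_L)-q(\hZ)+q(L).
\]
\item The graph $\Gamma$ is an irrational star with centre $c$, $L\in\{0,E_c/2\}$, and $h^1(\Theta_L)=h^1(\Theta_L/\Theta_{E_c})$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $k$ as in (\ref{eq:vanish}). After removing a proper analytic subset of $T$, we can suppose that $h^1(\Theta)$, $\rank\rho_t$ and all the numbers $h^1(\Theta_L/\Theta_{Z'})$ with $L\leq Z'\leq L+kF$ are constant. It is then enough to prove the statement at one point.

Let $Z$ be the polar cycle of a generic element of $W_{L,t}$. By (\ref{eq:duality}), it is the smallest cycle $Z\geq L$ such that $h^1(\Theta_L/\Theta_Z)=h^1(\Theta_L)$. So it does not depend on $t$. By Grauert's base change theorem, the spaces $W_{L,t}=H^0(Q_Z/Q_L)$ form a vector bundle $\mathcal W$ over $T$, whose sections are the sections of the relative sheaf $Q_Z/Q_L$.

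If case (b) of Proposition \ref{prop:kernel} holds for $Z$, we get (2). From now on, we suppose that it does not.

\emph{Step 1: choice of a point of $\mathcal W$.} Start from a point $(t_0,\alpha_0)\in\mathcal W$ with polar cycle $Z$. Choose the circles $\gamma_i$, $i\in I$, as in \S\ref{sub:setting}, and extend the coordinates near $\gamma_i$ to coordinates $(x,y,t)$ on $\mathcal M$, with $\mathcal E=\{x=0\}$. The \emph{periods}
\[
\Phi_i(t,\alpha)=\int_{\gamma_i}\frac wu\,\dd y,\qquad i\in I,
\]
are holomorphic functions on a small connected neighborhood of $(t_0,\alpha_0)$ in $\mathcal W$. Let $J\subset I$ be the set of indices for which $\Phi_i$ is constant. We choose $(t,\alpha)$ in this neighborhood, with polar cycle $Z$, such that
\begin{equation}\label{eq:irrational}
\Phi_i(t,\alpha)\notin2\pi\sqrt{-1}\,\mathbb Q\qquad\text{for all }i\in I\setminus J .
\end{equation}
We apply Section \ref{sec:kernel} to $M_t$, $\alpha$ and $J$. It provides $\hZ$, the fields $Y_i$, and the map $\mathfrak L:\mathfrak g\to W_0$.

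Let $s\mapsto(t(s),\alpha_s)$ be a germ of holomorphic curve in $\mathcal W$ through $(t,\alpha)$. Near $\gamma_i$, let a dot denote the derivative at $s=0$ in the coordinates $(x,y)$. By (\ref{eq:Y}), the form $\dot\alpha(Y_i)$ has a logarithmic pole with residue $(\dot w/u-w\dot u/u^2)\,\dd y$. Hence
\begin{equation}\label{eq:period}
\oint_{\gamma_i}\dot\alpha(Y_i)=\pm\frac{\dd}{\dd s}\Big|_{s=0}\Phi_i(t(s),\alpha_s)=0\qquad\text{for }i\in J .
\end{equation}

\emph{Step 2: the dimension of $\mathfrak g$.} Apply (\ref{eq:period}) with $t(s)=t$. Then $\dot\alpha$ is an arbitrary element of $W_L$, which is the dual of $H^1(\Theta_L/\Theta_{\hZ})$. So $[\gamma_i,Y_i]=0$ in this group, and each $Y_i$, $i\in J$, is the jump of a section of $\Theta_L/\Theta_{\hZ}$. With Lemma \ref{lem:chi}, we obtain
\[
\dim\mathfrak g=h^0(\Theta_L/\Theta_{\hZ})+|J|=h^1(\Theta_L)-q(\hZ)+q(L)+|J| .
\]

\emph{Step 3: the kernel of $\mathfrak L$ has dimension at most $|J|$.} Let $i\in J$ be such that $Z_i=2a+1$ is odd. On the subspace of $\ker\mathfrak L$ formed by the elements of order at least $a+\frac12$ along $E_i$, consider the value of the coefficient $h$ of $x^a\,x\partial_x$ at a fixed point of $\gamma_i$. Extend this linear form to a linear form $\ell_i$ on $\ker\mathfrak L$.

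Let $X\in\ker\mathfrak L$ be non-zero, and let $i\in I$ be given by Proposition \ref{prop:kernel}(a). The function $h$ is a non-zero solution of $uh'=awh$, so it does not vanish on $\gamma_i$, and
\[
\Phi_i(t,\alpha)=\frac1a\int_{\gamma_i}\frac{\dd h}{h}\in2\pi\sqrt{-1}\,\mathbb Q .
\]
By (\ref{eq:irrational}), $i$ belongs to $J$, and $\ell_i(X)\neq0$. So the forms $\ell_i$ have no common non-zero root in $\ker\mathfrak L$.

\emph{Step 4: the image of $\mathfrak L$ annihilates the image of $\rho_t$.} Let $X\in\mathfrak g$, and let $v$ be tangent to $T$ at $t$. Take a curve $(t(s),\alpha_s)$ as above with $t'(0)=v$, and pull the family back to it. Choose the discs $\Delta$ disjoint from the $\gamma_i$. Let $\xi$ be a lift of $\partial_s$ tangent to $\mathcal D$, with jump $\zeta$ along $\partial\Delta$, so that $\rho_t(v)=[\partial\Delta,\zeta]$.

The local flows of $\xi$ map fibres to fibres and preserve $\mathcal D$. Therefore
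\[
\beta=(\Lie_\xi\alpha_s)|_{s=0}
\]
is a section of $Q_Z/Q_L$ with jump $\Lie_\zeta\alpha$ along $\partial\Delta$. Then $\beta(X)$ is a section of $K(*E)/K$ with jumps along $\partial\Delta$ and the $\gamma_i$, and (\ref{eq:stokes}) gives
\[
\oint_{\partial\Delta}(\Lie_\zeta\alpha)(X)+\sum_{i\in J}c_i\oint_{\gamma_i}\beta(Y_i)=0 .
\]
Near $\gamma_i$, write $\xi=\partial_s+\zeta_i$ with $\zeta_i\in\Theta$, so that $\beta=\dot\alpha+\Lie_{\zeta_i}\alpha$. By (\ref{eq:skew}), (\ref{eq:period}) and the relation $\Lie_{Y_i}\alpha\in Q$,
\[
\oint_{\gamma_i}\beta(Y_i)=\oint_{\gamma_i}\dot\alpha(Y_i)-\oint_{\gamma_i}(\Lie_{Y_i}\alpha)(\zeta_i)=0 .
\]
Using (\ref{eq:skew}) again, we conclude that $\oint_{\partial\Delta}(\Lie_X\alpha)(\zeta)=0$. This says that $\mathfrak L(X)$ vanishes on $\rho_t(v)$.

By Step 4, the corank of $\rho_t$ is at least $\dim\mathfrak g-\dim\ker\mathfrak L$. Steps 2 and 3 then give (1).
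\end{proof}

\begin{rem}
If all the $E_i$ are rational, then $I$ is empty, there are no jumps, and $\mathfrak L$ is injective. In general, the relation (\ref{eq:period}) between $Y_i$ and $\Phi_i$ is an analogue of Goldman's relation between twist flows and holonomy functions \cite{Goldman}.
\end{rem}

\subsection{The number of moduli.}

\begin{thm}\label{thm:moduli}
For every graph $\Gamma$, one has $\dim\MM(\Gamma)=m(\Gamma)$. Every pair with graph $\Gamma$ satisfies $h^1(\Theta)\geq m(\Gamma)$, and equality holds outside a proper analytic subset of the base of any complete family. If $\Gamma$ is not an irrational star, then $m(\Gamma)=\max_Zq(Z)$.
\end{thm}

\begin{proof}
Apply Proposition \ref{prop:main} with $L=0$ to any family. In case (1), the generic rank of $\rho$ is at most $q(\hZ)$. In case (2), it is at most
\[
h^1(\Theta)=h^1(\Theta|_{E_c})=q(E_c)+1=4g_c-3+\delta_c ,
\]
by (\ref{eq:h0}). So the generic rank never exceeds $m(\Gamma)$, and it never exceeds $\max q$ if $\Gamma$ is not an irrational star.

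For a complete family, the rank is $h^1(\Theta)$, which is at least $m(\Gamma)$ by (\ref{eq:lowerm}). Since complete families exist, all the assertions follow from Proposition \ref{prop:dim}.
\end{proof}

\subsection{Valuations of the Saito module.}

A fibre of a complete family is \emph{very general} if its parameter avoids the countably many analytic subsets given by Proposition \ref{prop:main} as $L$ varies. For a cycle $L$, put
\[
m_L=\max_{Z\geq L}q(Z).
\]

\begin{thm}\label{thm:saito}
Consider a very general pair and a cycle $L$. If $\Gamma$ is an irrational star with centre $c$, suppose that $L\notin\{0,E_c/2\}$. Then
\[
h^1(\Theta_L)=m_L-q(L)\qquad\text{and}\qquad\dim\frac{H^0(\Theta)}{H^0(\Theta_L)}=m(\Gamma)-m_L .
\]
If $\Gamma$ is not an irrational star, then $L$ is the cycle of orders of an element of $H^0(\Theta)$ if and only if $q(Z)<q(L)$ for every $Z>L$.
\end{thm}

\begin{proof}
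As $\rho_t$ is onto, Proposition \ref{prop:main} gives $h^1(\Theta_L)\leq m_L-q(L)$. The reverse inequality is (\ref{eq:lower}). By the long exact sequence of $\Theta_L\subset\Theta$, the codimension of $H^0(\Theta_L)$ equals
\[
\chi(\Theta/\Theta_L)-h^1(\Theta_L)+h^1(\Theta)=m(\Gamma)-m_L .
\]

A complex vector space is not a finite union of proper subspaces. So $L$ is a cycle of orders if and only if $H^0(\Theta_{L+E_i/2})\neq H^0(\Theta_L)$ for every $i$. This reads $m_{L+E_i/2}<m_L$ for every $i$, which means that $L$ is the only cycle $Z\geq L$ with $q(Z)=m_L$.
\end{proof}

\section{Examples and consequences.}

\subsection{One exceptional curve.}

Suppose that $E$ is irreducible, of genus $g$ and self-intersection $-d$, and that $C$ has $\delta$ components. For an integer $k\geq0$,
\begin{align*}
q(kE)&=4k(g-1)+k\delta-dk(k-1),\\
q\big((k+\tfrac12)E\big)&=(4k+3)(g-1)+(k+1)\delta-dk^2 .
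\end{align*}

Take $\delta=0$ and $g\geq2$. For $k\geq2$, the value $q(kE)$ is at most the larger of the two adjacent half-integral values. Hence the singularities resolved by one smooth curve of genus $g$ and self-intersection $-d$ have
\[
\max\Big\{4g-3,\ \max_{k\geq0}\big((4k+3)(g-1)-dk^2\big)\Big\}
\]
moduli. The first term counts the cones, which depend on a curve and a line bundle.

Take now $g=0$, $d=1$ and $\delta=n\geq3$. This is the topological class of the plane curve $x^n+y^n=0$. The two values above are $k(n-3-k)$ and $(k+1)(n-3-k)$. Their maximum is $\fl{(n-2)^2/4}$, which is Granger's formula \cite{Granger}.

\subsection{The Saito number of a plane curve.}

Let $\Gamma$ be the graph of the minimal embedded resolution of a singular plane curve of multiplicity $\nu$, and let $E_1$ be the first exceptional curve. The vector fields tangent to the curve lift to sections of $\Theta$. If $X$ has multiplicity $s$, its order along $E_1$ is $s-\frac12$ when $X$ is dicritical, and $s-1$ otherwise. Theorem \ref{thm:moduli} contains the lower bound of Genzmer.

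\begin{cor}[\cite{G2}]
Suppose that the curve is generic, in the sense that $h^1(\Theta)=m(\Gamma)$. Then $s\geq\ce{\nu/2}-1$ if $X$ is dicritical, and $s\geq\fl{\nu/2}$ otherwise.
\end{cor}

\begin{proof}
Let $Z$ be maximal among the cycles with $q(Z)=m(\Gamma)$. By (\ref{eq:lower}), $H^0(\Theta/\Theta_Z)=0$, so $X$ has order at least $Z_1$ along $E_1$. Let $A$ be the total transform of $E_1$. Then
\[
0>q(Z+A)-q(Z)=(2Z+2K+D+A)\cdot A=-2Z_1+\nu-4 .
\]
Hence $2Z_1\geq\nu-3$, which gives both bounds.
\end{proof}

\subsection{Graphs without moduli and rational graphs.}

For $C=\emptyset$, the minimal graphs without moduli are known through the lists of Laufer \cite{LauferTaut}. Theorem \ref{thm:moduli} characterizes them, with or without a curve, by a single inequality. Indeed, $4g_i-3+\delta_i$ is positive if $g_i\geq1$, and equals $q(E_i/2)$ if $g_i=0$.

\begin{cor}
One has $\dim\MM(\Gamma)=0$ if and only if all the $E_i$ are rational and $q(Z)\leq0$ for every cycle $Z$.
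\end{cor}

Finally, for the minimal good resolution of a rational singularity, Wahl conjectures that $h^1(\Theta)\leq h^1(\OO(-K-E))$ \cite{Wahl}. With $C=\emptyset$, the definition of $q$ can be rewritten as
\[
q(Z)=-\chi\big(\OO(-K-E)|_{\ce Z}\big)-\chi(\fl Z)-n(Z).
\]
The first term is at most $h^1(\OO(-K-E))$, and $\chi(\fl Z)\geq0$ on a rational singularity. We obtain the following.

\begin{cor}
For every rational singularity, $\dim\MM(\Gamma)\leq h^1(\OO(-K-E))$. In particular, Wahl's inequality holds for the generic singularity with any given rational graph.
\end{cor}

For special singularities, $h^1(\Theta)$ can exceed $\dim\MM(\Gamma)$, and our results do not settle Wahl's conjecture for them.

\end{document}
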